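# Kolyvagin's conjecture and the Selmer converse at every Eisenstein prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a newform of weight two and trivial character, and let $\lambda\mid p$ be a prime at which its residual representation is reducible. We prove Kolyvagin's conjecture for $(f,\lambda)$: the derived Heegner classes are non-zero, and their depth determines the Selmer corank, however large it is. There is no hypothesis on $p$, the reduction type, rational torsion or complex multiplication. In particular, the converse to the Gross–Zagier–Kolyvagin theorem holds at $\lambda$ for the abelian variety of $f$, in every dimension.

## 1. Introduction

### 1.1 Results

Let $f=\sum a_n\mathsf q^n$ be a newform of weight 2 on $\Gamma_0(N)$, and let $\mathcal O_f$ be the ring of integers of its Hecke field. Let $A/\mathbb Q$ be an abelian variety with $\mathcal O_f$-action in the isogeny class attached to $f$. A prime $\lambda\mid p$ of $\mathcal O_f$ is *Eisenstein* if $A[\lambda]$ is reducible over $\overline{\mathbb F}_p$. Write $r(A)$ for the $\mathcal O_{f,\lambda}$-corank of $\mathrm{Sel}_{\lambda^\infty}(A/\mathbb Q)$.

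Let $K$ be an imaginary quadratic field of discriminant $D<-4$ in which every prime dividing $Np$ splits. Put $r^+=r(A)$ and $r^-=r(A^K)$, where $A^K$ is the quadratic twist.

A *Kolyvagin prime of level $j$* is a prime $q\nmid NpD$ whose Frobenius on $K(A[p^j])$ is conjugate to complex conjugation $\tau$. For a squarefree product $n$ of such primes, let $c_j(n)\in H^1(K,T_\lambda A/p^j)$ be Kolyvagin's derived Heegner class. Its construction, which includes a fixed power of $p$ to allow for torsion, is recalled in §4.1.

Say that the system is *non-zero in depth $m$* if there is a constant $b$ such that, for every $j$, some $c_j(n)$ with $n$ a product of $m$ primes has order at least $p^{j-b}$. Kolyvagin's conjecture [Ko] asserts that some $c_j(n)$ is non-zero.

**Theorem A.** *If $\lambda$ is Eisenstein, the system is non-zero in some depth. The least such depth is $\max(r^+,r^-)-1$.*

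**Theorem B.** *If $\lambda$ is Eisenstein and $r(A)=r\le1$, then $\operatorname{ord}_{s=1}L(f^\sigma,s)=r$ for every conjugate $f^\sigma$ of $f$. Moreover $\operatorname{rank}A(\mathbb Q)=r\dim A$, and the Tate–Shafarevich group of $A/\mathbb Q$ is finite.*

### 1.2 Previous results and what is new

Kriz's main theorem [Kr] is the converse in corank at most one for elliptic curves over $\mathbb Q$ with CM by a maximal order, at the prime $p$ ramified in the CM field. Such a curve has a rational $p$-isogeny, so this is a special case of Theorem B.

**Converse theorems.** For CM forms and all $p$, the converse is due to Burungale–Tian [BT1] in corank zero and Fan–Wan [FW] in corank one. OpenAI [OA] has announced it for every elliptic curve over $\mathbb Q$ and every $p$, together with the Birch–Swinnerton-Dyer formula in those coranks; see also [BT2, BT3]. At odd Eisenstein primes it was known under semistability or potential ordinarity hypotheses, by Castella–Grossi–Lee–Skinner [CGLS] and Keller–Yin [KY].

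**Kolyvagin's conjecture.** W. Zhang [Zh] proved the first general cases. For later work see [Sw, BCGS, Ki, LZ], and [Su] for a criterion at $p=2$. At Eisenstein primes, the best result I know is that of Burungale–Castella–Grossi–Skinner [BCGS]. It treats elliptic curves with good ordinary reduction at an odd $p$, when the isogeny character restricted to $G_{\mathbb Q_p}$ is neither trivial nor cyclotomic.

The present paper goes further in two directions.

* Theorem A holds in **every corank** and removes all these local hypotheses. To my knowledge it is new even for Kriz's curves, such as $y^2=x^3-d^2x$ at $p=2$ and $x^3+y^3=d$ at $p=3$.
* Theorem B holds in **every dimension**, with arbitrary reduction at $p$, including $p=2$.

Non-Eisenstein primes are not treated. No result of [Kr], [FW] or [OA] is used.

### 1.3 Method

We deform along ring class characters ramified only at auxiliary primes. Such tame deformations appear in [OA], with split primes. Ours use inert primes and are non-trivial at $p$. We handle them by ultrapatching, as in [Sw].

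The main new point (§3) is that the deformation can be chosen so that a Greenberg Selmer complex has $\mu$-invariant zero. An Eisenstein congruence in the style of Kriz–Li [KLi] then shows that its determinant has as many zeros as the square of a Heegner logarithm (§5). Kolyvagin's argument gives a divisibility between the two (§6), which must therefore be an equality. This way of comparing degrees comes from Greenberg–Vatsal [GV] and [CGLS].

Besides Galois duality and the classical theory of modular curves and complex multiplication, we use the following published results.

* **(I1)** The image of Galois on $T_pA$ contains an open group of homotheties [Bo]. The representation $V_\lambda A$ is absolutely irreducible on every open subgroup, unless $f$ has CM by a field $K_0$ and the subgroup fixes $K_0$ [Ri].
* **(I2)** The Heegner point $y_K\in A(K)$ is non-torsion if and only if $L(f^\sigma/K,s)$ has a simple zero at $1$ for all $\sigma$ [GZ]. If $\operatorname{ord}_{s=1}L(f,s)=r\le1$, then $A(\mathbb Q)$ has rank $r\dim A$ and the Tate–Shafarevich group is finite [KLo].
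* **(I3)** There is an imaginary quadratic $K$, split at any prescribed finite set of primes, with $\operatorname{ord}_{s=1}L(f\otimes\chi_K,s)\le1$ [BFH].
* **(I4)** The Tamagawa number conjecture at $s=0$ holds for abelian characters of $K$ at split primes [BH]. The form we need is Theorem 5.4.

## 2. Patched cohomology

Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\overline{\mathbb Q}_p$, with $\operatorname{val}(p)=1$. Let $L\subset\overline{\mathbb Q}_p$ be a sufficiently large finite extension of $\operatorname{Frac}\mathcal O_{f,\lambda}$, with ring of integers $O$ and residue field $k$. Put $T=T_\lambda A\otimes O$, $V=T\otimes L$ and $\Lambda=O[[t]]$.

There is a Dirichlet character $\varphi$, of order prime to $p$ and unramified outside $Np$, such that the constituents of $T\otimes k$ are the reductions of
$$Y'=O(\varphi^{-1})(1),\qquad Y''=O(\varphi).$$

Write the set of primes of $K$ dividing $Np$ as $S=S^+\sqcup\overline{S^+}$. The set $S^+$ contains the prime $\mathfrak p\mid p$ induced by our embedding, and it supports the ideal of norm $N$ used to define Heegner points. Frobenius elements are arithmetic, and $K[n]$ denotes the ring class field of conductor $n$.

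By (I1), $V|_{G_K}$ is absolutely irreducible. Choose $\gamma\in G_K$ acting on $T_pA$ as a homothety of infinite order, and put $\gamma_0=\gamma\tau\gamma\tau$. This is again such a homothety, and it fixes every $K[n]$. Hence a single power $p^e$ kills all the groups $A(K[n])[p^\infty]$.

### 2.1 Ultraprimes and complexes

Fix a non-principal ultrafilter on $\mathbb N$. Limits in $i$, and the phrase "for most $i$", refer to it.

An *ultraprime* $q$ is a sequence of Kolyvagin primes $q_i$ whose levels tend to infinity. Choose places above them and Frobenius lifts $F_q=(F_{q_i})$ whose actions on $T_pA$ tend to that of $\tau$. Choose also lifts $\sigma_q$ of generators of tame inertia. The element $\mathrm{Fr}_q=F_q^2$ fixes all ring class fields, since these are generalized dihedral over $\mathbb Q$. For a finite set $n$ of distinct ultraprimes, put $n_i=\prod_{q\in n}q_i$ and write $nq$ for $n\cup\{q\}$.

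A *tame character* of conductor $c$ is a sequence of homomorphisms $\nu_i:\mathrm{Gal}(K[c_i]/K)\to\mathbb Z/p^{j_i}$ with $j_i\to\infty$. We may lower the $j_i$ freely, provided they still tend to infinity. The abstract group $\mathbf G=\prod_iG_K$ acts on Galois lattices by taking limits. It has characters
$$\nu=\lim\nu_i:\mathbf G\to\mathbb Z_p,\qquad \chi=(1+t)^\nu .$$
For $v\in S$ write $\chi(v)=\chi(\mathrm{Frob}_v)$.

Let $Y$ be $T$, $Y'$, $Y''$ or a Tate dual of these, and let $n\supseteq c$. Twist $Y\otimes(O/p^{j_i})[\mathbb Z/p^{j_i}]$ by $\pm\nu_i$. Consider its local cohomology complexes, and its global complex with ramification allowed at $Npn_i$.

These complexes are perfect and lie in degrees $[0,2]$, also for $p=2$, because $K$ is totally imaginary. Their minimal free models have bounded ranks, because the number of ramified places is fixed. Lift their matrices to the compact ring $\Lambda$ and take limits. This gives finite free $\Lambda$-complexes $R\Gamma_n$ and $R\Gamma_v$. For a $\Lambda$-module $B$, denote their cohomology after tensoring with $B$ by $H^a_n(Y\otimes B(\chi^{\pm1}))$ and $H^a_v(Y\otimes B(\chi^{\pm1}))$.

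Over each finite quotient of $\Lambda$, the patched complex equals the actual Galois cohomology complex for most $i$. Maps and homotopies are also finite collections of matrices, so they pass to the limit. Thus the following hold after any base change:

* the long exact sequences and the localization sequence for enlarging $n$;
* the Euler characteristic formulas;
* local duality and Poitou–Tate duality.

At $v\in S$ we recover ordinary continuous cohomology.

At $q\notin c$ the local action on the coefficient module $W$ is trivial. Evaluation at $\mathrm{Fr}_q$ and $\sigma_q$ gives
$$H^1_q(W)=H^{\rm ur}_q\oplus H^{\rm tr}_q\cong W\oplus W,$$
where $H_q^{\rm ur}=\{x:x(\sigma_q)=0\}$ and $H^{\rm tr}_q=\{x:x(\mathrm{Fr}_q)=0\}$.

Put $\mathbf T=T\otimes\Lambda(\chi)$. The representation $V$ is symplectic and $\mathrm{Ind}_K^{\mathbb Q}\chi$ is orthogonal. After inverting $p$, Shapiro's lemma therefore turns local duality into a **symmetric** pairing $\langle\,,\rangle$ between $H^1_v(\mathbf T)$ and $H^1_{\bar v}(\mathbf T)$. Both $H_q^{\rm ur}$ and $H_q^{\rm tr}$ are isotropic, since the cup square of a scalar-valued homomorphism is killed by 2.

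### 2.2 Chebotarev

Let $\mathcal N\subset\mathbf G$ be the subgroup that acts trivially on $T_pA$ and is killed by $\nu$. Let $B$ be the residue field of a height-one prime of $\Lambda$.

**Lemma 2.1.** *A class $x\in H^1_n(Y\otimes B(\chi^{\pm1}))$ restricts to an equivariant homomorphism on $\mathcal N$. Put $\Phi_x(g)=x(g)+x(\tau g\tau)$.*

1. *If $x\neq0$, then $x|_{\mathcal N}\ne0$ in each of these cases: $Y=T$ and $\operatorname{char}B=0$; or $\operatorname{char}B=p$ and $\nu(\sigma_q)\neq0$ for some $q\in c$.*
2. *Given $g\in\mathcal N$ and finitely many such classes, there is a new ultraprime $q$ with $F_q\in\tau\mathcal N$ and $x(\mathrm{Fr}_q)=\Phi_x(g)$ for each of them.*

*Proof.* With finite coefficients, a patched class is a sequence of classes $x_i$, and $g\mapsto\lim x_i(g_i)$ is a cocycle on $\mathbf G$. It is a coboundary only if $x_i$ is one for most $i$. Taking inverse limits and then fractions embeds $H^1_n$ in the cohomology of $\mathbf G$.

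In the two cases of (1), the element $\gamma_0$, respectively $\sigma_q$, is central in $\mathbf G/\mathcal N$ and acts by a scalar other than 1. So $H^1(\mathbf G/\mathcal N,-)=0$.

For (2), choose $q_i$ with Frobenius $\tau g_i$ in a finite Galois extension of $\mathbb Q$ that contains $K[c_i](A[p^i])$. Take this extension large enough that the cocycles at index $i$ factor through it, at the first $i$ finite levels of coefficients. Then use $(\tau g)^2=(\tau g\tau)g$. ∎

## 3. A deformation with $\mu$-invariant zero

Call $\nu$ *admissible* if it is surjective, $\chi(v)\ne1$ for all $v\in S$, and $\chi(\sigma_q)\neq1$ for all $q\in c$. Define
$$C(Y)=\mathrm{Cone}\Big(R\Gamma_c(Y\otimes\Lambda(\chi))\to\bigoplus_{v\in S^+}R\Gamma_v(Y\otimes\Lambda(\chi))\Big)[-1].$$
The subscript $c$ always denotes the conductor. Put $\mathbb F=k((t))$.

**Proposition 3.1.** *There is an admissible $\nu$ for which $C(Y')\otimes\mathbb F$ is acyclic.*

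*Proof.* **Step 1: admissible characters exist.** Let $h$ be the class number of $K$. For an ideal $\mathfrak a$, write $\mathfrak a^h=(\alpha)$ and put $\beta_{\mathfrak a}=\alpha/\bar\alpha$. For an ultraprime $q$, the residue symbols
$$\mathfrak a\longmapsto\beta_{\mathfrak a}^{(q_i^2-1)/p^{j_i}}\bmod q_i$$
take values in $\mu_{p^{j_i}}\cong\mathbb Z/p^{j_i}$. They define a tame character $\nu_q$ of conductor $q$. On inertia, the symbol is $\pm h(1-q_i)$ times a surjection. Since $1-q_i\to2$, we have $\nu_q(\sigma_q)\ne0$.

For $v\in S$ we have $\nu_q(\mathrm{Frob}_v)=x_v(\mathrm{Fr}_q)$, where $x_v\in H^1(K,\mathbb Z_p(1))$ is the Kummer class of $\beta_v$. This class is non-torsion. Since $\gamma_0$ acts non-trivially on $\mathbb Q_p(1)$, it stays non-zero over $K(A[p^\infty])$.

Choose $g$ fixing this field with $x_v(g)\neq0$ for all $v\in S$. As $\bar\beta_v=\beta_v^{-1}$, we have $x_v((\tau g)^2)=2x_v(g)\ne0$. Take $q$ with Frobenius elements tending to $\tau g$. Dividing $\nu_q$ by a power of $p$ makes it surjective, and hence admissible.

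**Step 2: lowering the Selmer dimension.** Let $\nu$ be admissible and put $W=Y'\otimes\mathbb F(\chi)$. At places of $S\cup c$ away from $p$, the local cohomology of $W$ vanishes. At $\mathfrak p$ it is a line in degree 1. Thus $C(Y')\otimes\mathbb F$ has Euler characteristic zero and cohomology only in degrees 1 and 2. By duality, the spaces
$$\{x\in H^1_c(W):x_{\mathfrak p}=0\},\qquad \{y\in H^1_c(W^*(1)):y_{\bar{\mathfrak p}}=0\}$$
have the same dimension $d(\nu)$, and acyclicity means $d(\nu)=0$.

Suppose $d(\nu)>0$, and choose non-zero $x$ and $y$ in these spaces. Under conjugation by $\mathbf G$, the homomorphisms $x(g)$ and $x(\tau g\tau)$ on $\mathcal N$ transform by characters whose ratio is $\chi^2\ne1$. So $\Phi_x\ne0$, and likewise $\Phi_y\ne0$. A group is not a union of two proper subgroups. Lemma 2.1 therefore gives $q$ with $x(\mathrm{Fr}_q)\ne0$ and $y(\mathrm{Fr}_q)\neq0$.

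By global reciprocity against $y$, every class in $H^1_{cq}(W)$ that vanishes at $\mathfrak p$ is unramified at $q$. Hence
$$\dim\{x'\in H^1_{cq}(W):x'_{\mathfrak p}=0,\ x'(\mathrm{Fr}_q)=0\}=d(\nu)-1.\tag{3.1}$$

For large $b$, the character $\nu+p^b\nu_q$ is admissible of conductor $cq$. Let $W_b$ be the corresponding twist of $Y'\otimes k[[t]]$, and let $W_\infty$ be the twist by $\nu$. Since $\mathrm{Fr}_q$ acts trivially, evaluating 1-cochains at it is a map of complexes. So we can form
$$E_b=\mathrm{Cone}\big(R\Gamma_{cq}(W_b)\to R\Gamma_{\mathfrak p}(W_b)\oplus W_b[-1]\big)[-1].$$

The minimal models of $E_b$ and $E_\infty$ agree modulo $t^{p^b}$. Non-zero minors of the differentials of $E_\infty$ therefore stay non-zero for large $b$. By (3.1), $\dim H^1(E_b\otimes\mathbb F)\le d(\nu)-1$.

For finite $b$ we have $H^1_q(W_b\otimes\mathbb F)=0$, so the condition at $\mathrm{Fr}_q$ is automatic. Thus $d(\nu+p^b\nu_q)<d(\nu)$, and induction finishes the proof. ∎

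**Fix such a $\nu$ from now on.**

Let $C$ be a finite free $\Lambda$-complex with $C\otimes\mathbb F$ acyclic. For height-one primes $P\not\ni p$, put
$$\operatorname{ord}_PC=\sum_a(-1)^a\operatorname{length}H^a(C)_P,\qquad \deg C=\sum_P\deg P\cdot\operatorname{ord}_PC.$$
Here $\deg P$ is the degree of the distinguished polynomial generating $P$. Define the degree of a non-zero element of $\Lambda[1/p]$ in the same way.

For a $p$-power root of unity $\zeta$, let $O_\zeta$ be the ring of integers of $L(\zeta)$, with $t\mapsto\zeta-1$. For a finite $O_\zeta$-module $X$, let $|X|$ be the valuation of its Fitting ideal.

The determinant of $C$ is an alternating product of minors, which can be chosen non-zero in $k[[t]]$. Weierstrass preparation gives
$$\deg C=\sum_a(-1)^a\dim_kH^a(C\otimes k[[t]]),\tag{3.2}$$
and, for $\zeta$ of sufficiently large order,
$$\sum_a(-1)^a|H^a(C\otimes O_\zeta)|=\deg C\cdot\operatorname{val}(\zeta-1).\tag{3.3}$$

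**Corollary 3.2.** *The complex $C(T)\otimes\mathbb F$ is acyclic, and $\deg C(T)=2\deg C(Y')$.*

*Proof.* Work over $k[[t]]$. There $C(T)$ is an extension of $C(Y')$ and $C(Y'')$, in some order. Poitou–Tate duality and conjugation by $\tau$ identify the dual of $C(Y'')$, shifted by $-3$, with the variant of $C(Y')$ in which $S^+$ is replaced by $S^+\cup c$.

At $q\in c$, the local $H^0$ vanishes, while $H^1$ and $H^2$ both have dimension $\operatorname{ord}_t(\chi(\sigma_q)-1)$. So $C(Y'')$ has finite cohomology and the same alternating sum (3.2) as $C(Y')$. ∎

## 4. Heegner classes

### 4.1 Twisted derivatives

Fix a non-constant Hecke-equivariant map $\pi:X_0(N)\to A$ with $\pi(\infty)=0$. Let $y_n\in A(K[n])$ be the image of the Heegner point of conductor $n$.

For an inert prime $q\nmid n$, the group $\mathrm{Gal}(K[nq]/K[n])$ is generated by $\sigma_q$ and has order $q+1$. We have $\mathrm{Tr}_q\,y_{nq}=a_qy_n$. Modulo any prime above $q$, the point $y_{nq}$ reduces to the Frobenius image of the reduction of $y_n$ [Gr, Prop. 3.7].

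First work at a single index $i$. Reduce $\nu_i$ modulo $p^j$, and let $n$ be a multiple of $c_i$ whose primes have level at least $2j+1$. Let $G_K$ act diagonally, through $\chi$, on $A(\overline K)\otimes\mathbb Z[\mathbb Z/p^j]$. With $u=\chi(\sigma_q)$, put
$$[a]=1+u+\dots+u^{a-1},\qquad D_q=\sum_{a=1}^q\sigma_q^a\otimes[a].$$
Direct expansion gives
$$(\sigma_q\otimes u-1)D_q=[q+1]-\mathrm{Tr}_q,\qquad (u-1)D_q=\sum_{a=0}^q(\sigma_q\otimes u)^a-\mathrm{Tr}_q.\tag{4.1}$$

Put $P_n=\sum_g g\big(\prod_{q\mid n}D_q\big)y_n$, where $g$ runs over fixed lifts of the elements of $\mathrm{Gal}(K[1]/K)$. Both $[q+1]$ and $a_q$ are divisible by $p^j$, so $P_n$ is invariant modulo $p^j$.

Choose $Q$ with $p^jQ=P_n$. Choose $b_g$, defined over $K[n]$, with $p^jb_g=(g-1)P_n$. Following McCallum [Mc], form the cocycle
$$g\longmapsto p^e\big((g-1)Q-b_g\big).\tag{4.2}$$
The factor $p^e$ removes the ambiguity in $b_g$. The class is unramified outside $Npn$ and depends linearly on $P_n$ modulo $p^j$.

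Taking $\lambda$-components and limits gives $\kappa_n\in H^1_n(\mathbf T)$ for each set of ultraprimes $n\supseteq c$. With the trivial character, level $j$ suffices and the construction defines $c_j(n)$. Its limits are classes $\kappa^0_n\in H^1_n(V)$, defined for all $n$. For $n\supseteq c$, the class $\kappa_n$ specializes to $\kappa_n^0$ at $t=0$.

Let $\mathbf y\in H^1_c(\mathbf T)$ be the limit of the Kummer classes of $\sum_{g\in\mathrm{Gal}(K[c_i]/K)}gy_{c_i}\otimes\chi(g)$. The second identity in (4.1) gives
$$p^e\mathbf y=\prod_{q\in c}(\chi(\sigma_q)-1)\cdot\kappa_c.\tag{4.3}$$

**Lemma 4.1.** *For $n\supseteq c$ and $q\notin n$,*
$$\kappa_{nq}(\sigma_q)=\tau\,\kappa_n(\mathrm{Fr}_q),\qquad\kappa_{nq}(\mathrm{Fr}_q)=0,$$
*where $\tau$ acts on the factor $T$. The same relations hold for all the $\kappa^0_n$.*

*Proof.* Reduce (4.2) modulo the chosen place above $q$. The Frobenius endomorphism $F$ acts as $\tau$ on $A[p^j]$. It satisfies $F^2-1=p^j(aF-b)$, where $a=a_q/p^j$ and $b=(q+1)/p^j$. Using (4.1) and the congruence for $y_{nq}$, we get
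$$\kappa_n(\mathrm{Fr}_q)=p^e(aF-b)\tilde P_n,\qquad\kappa_{nq}(\sigma_q)=p^e(a-bF)\tilde P_n.$$
Since $F^2\tilde P_n=\tilde P_n$, the first relation follows. Also $\tilde P_{nq}=\tfrac{q(q+1)}2F\tilde P_n$, so $\kappa_{nq}(\mathrm{Fr}_q)=\tfrac{q(q+1)}2F\kappa_n(\mathrm{Fr}_q)=0$. ∎

### 4.2 The local condition at $p$

For $\ell\mid Np$, put
$$P_\ell(X)=\begin{cases}1-a_\ell X/\ell&\ell\mid N,\\ 1-a_\ell X/\ell+X^2/\ell&\ell\nmid N.\end{cases}$$
For $v\in S^+$ above $\ell$, put $\mathcal E_v=P_\ell(\chi(v)^{-1})$.

Let $\mathcal A$ be the Néron model of $A$ over $\mathbb Z_p$. The identity component of its special fibre is:

* abelian, with $F^2-a_pF+p=0$, if $p\nmid N$;
* a torus, with $F=a_pp$, if $p\parallel N$;
* unipotent, if $p^2\mid N$.

In every case, **a non-zero integer multiple of $pP_p(F)$ kills the special fibre.**

Let $v\mid p$ and $\Lambda_m=\Lambda/((1+t)^{p^m}-1)$. Choose a finite unramified extension $E/\mathbb Q_p$, with group $\Delta$, over which the $\Lambda_m$-valued character $\chi$ is trivial. Put $A^1(E)=\exp(p^2\operatorname{Lie}\mathcal A\otimes\mathcal O_E)$. Let the subscript $O$ denote $\lambda$-adic completion followed by extension of scalars. Kummer theory gives
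$$U_{v,m}=(A^1(E)_O\otimes\Lambda_m)^\Delta\ \subset\ H^f_{v,m}=(A(E)_O\otimes\Lambda_m)^\Delta\ \subset\ H^1_v(T\otimes\Lambda_m).$$
Let $U_v\subset H_v^f\subset H^1_v(\mathbf T)$ be the inverse limits.

By unramified descent, $(\mathcal O_E\otimes\Lambda_m)^\Delta$ is free of rank one over $\Lambda_m$, generated by a unit of $\mathcal O_E\otimes\Lambda_m$. Hence $U_v$ is free of rank one over $\Lambda$ and surjects onto each $U_{v,m}$.

**Lemma 4.2.**

1. *The module $H^f_v$ has rank one and is the annihilator both of $U_{\bar v}$ and of $H^f_{\bar v}$. It contains $\operatorname{loc}_v\kappa_n$ and $\operatorname{loc}_v\mathbf y$. Also $\operatorname{loc}_v\kappa^0_n\in H^1_f(K_v,V)$.*
2. *The module $(H^f_{\mathfrak p}/U_{\mathfrak p})[1/p]$ is cyclic and killed by $\mathcal E_{\mathfrak p}$.*

*Proof.* (1) The group $U_{v,m}$ has finite index in $H^f_{v,m}$. So the annihilator statements hold at each level $m$ by Tate duality for abelian varieties, and they pass to the limit. Since $H^1_v(\mathbf T)$ has rank two, $H_v^f$ has rank one.

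Elements of $U_{v,m}$ are corestrictions of points from any finite unramified extension, because the trace on integer rings is surjective. The field $K[n_i]$ is unramified above $p$, and over it (4.2) is a Kummer class. The projection formula shows that $\kappa_n$ annihilates $U$. The same argument applies to $\mathbf y$ and $\kappa_n^0$.

(2) The $\lambda$-primary part of $\mathcal A(\overline{\mathbb F}_p)$ has finite exponent, unless $p\nmid N$ and $a_p$ is a $\lambda$-adic unit. In that case it is divisible of corank one, and Frobenius acts by the unit root $\alpha$ of $X^2-a_pX+p$.

So, up to bounded exponent, $H^f_{\mathfrak p,m}/U_{\mathfrak p,m}$ either vanishes or embeds, compatibly in $m$, in
$$(L/O\otimes\Lambda_m)[\alpha\chi(\mathfrak p)-1]\cong\Lambda_m/(\alpha\chi(\mathfrak p)-1).$$
Pass to the limit. The ring $\Lambda[1/p]$ is a principal ideal domain, and in it $\alpha\chi(\mathfrak p)-1$ divides $\mathcal E_{\mathfrak p}$. ∎

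Choose a basis $\mathbf u$ of $U_{\mathfrak p}$. Define $\mathcal L\in\Lambda[1/p]$ by
$$\prod_{v\in S^+}\mathcal E_v\cdot\operatorname{loc}_{\mathfrak p}\mathbf y=\mathcal L\,\mathbf u.\tag{4.4}$$

## 5. Counting the zeros of $\mathcal L$

**Proposition 5.1.** *We have $\mathcal L\neq0$ and $\deg\mathcal L=\deg C(Y')$.*

Choose $M$ divisible by $Np$ and by the conductor of $\varphi$, with the same prime factors as $Np$. Regard $\varphi^{\pm1}$ as characters modulo $M$, extended by zero. Let $\mathfrak M$ be the ideal of norm $M$ supported on $S^+$.

Let $\mathfrak Y$ be the $p$-adic formal scheme of ordinary non-cuspidal points on the component of $X_0(M^2)_{\mathbb Z_p}$ through $\infty$. It is smooth and affine, with geometrically irreducible special fibre [KM]. Thus the supremum norm of a rigid function on $\mathfrak Y$ equals that of its $\mathsf q$-expansion.

The Heegner point $x=x_{c_i}$ of conductor $c_i$ and level structure $\mathfrak M^2$ lies in $\mathfrak Y$, because $\mathfrak p$-power torsion is connected. So do its conjugates over $K$. For $\zeta$ of $p$-power order, put $\psi=\zeta^{\nu_i}$. For a function $\mathcal H$ on $\mathfrak Y$, put
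$$\mathcal H(\psi)=\sum_{g\in\mathrm{Gal}(K[c_i]/K)}\psi(g)\mathcal H(gx).$$

We always take $\zeta$ of large order and then work with most $i$. The character $\eta=\psi\varphi^{-1}$ of $G_K$ is then ramified at every prime dividing $c_i$, and non-trivial on the decomposition group at each $v\in S$.

### 5.1 The cusp form

**Lemma 5.2.** *The series $\mathcal F=\sum_{(n,M)=1}a_n\mathsf q^n/n$ is a rigid function on $\mathfrak Y$. There is a constant $b_0$, independent of $\zeta$, such that*
$$\operatorname{val}\mathcal L(\zeta-1)=b_0+\lim_i\operatorname{val}\mathcal F(\psi).$$

This is a form of the Bertolini–Darmon–Prasanna formula [BDP]. See [BT3] for another treatment of arbitrary reduction.

*Proof.* Let $\log_A$ be the logarithm attached to the differential that pulls back to $f\,d\mathsf q/\mathsf q$. Let $V_d:X_0(M^2)\to X_0(N)$ be the map $\mathsf q\mapsto\mathsf q^d$. Write $\prod_{\ell\mid M}P_\ell(V_\ell)=\sum_d w_dV_d$ formally.

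By the Néron mapping property, $\pi V_d$ extends over the ordinary locus of the component through $\infty$, including its cusps. On the special fibre, $\pi V_{dp}=F\pi V_d$. By §4.2, a non-zero integer multiple of $\sum w_d\pi V_d$ therefore maps into the formal group of $\mathcal A$. So $\sum w_d\log_A\pi V_d$ is rigid analytic. Its expansion at $\infty$ is $\mathcal F$.

On Heegner points, $V_d$ acts by the Artin symbol of the ideal of norm $d$ supported on $S^+$. Hence
$$\mathcal F(\psi)=\prod_{v\in S^+}\mathcal E_v(\zeta-1)\sum_g\psi(g)\log_A(gy_{c_i}).$$
Now apply $\log_A$ to (4.4). By the descent in §4.2, the logarithm of each specialization of $\mathbf u$ is a fixed non-zero constant times a unit. ∎

### 5.2 The Eisenstein series

Put
$$\mathcal G=\sum_{a,b\ge1}\varphi(a)\varphi^{-1}(b)\,\mathsf q^{ab}/a.$$
For $\ell\nmid M$ we have $a_\ell\equiv\varphi(\ell)+\ell\varphi^{-1}(\ell)$. Thus $\mathcal F\equiv\mathcal G$ modulo the maximal ideal of $O$.

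Let $\xi=e^{2\pi\sqrt{-1}/M}$ and $\hat\varphi(r)=M^{-1}\sum_{a\bmod M}\varphi(a)\xi^{-ar}$. For $a$ prime to $M$, we have $\hat\varphi(ar)=\varphi^{-1}(a)\hat\varphi(r)$.

For $(b,M)=1$, let $g_{r,b}(z)$ be the Siegel function of the point $r/M+bz$ on $\mathbb C/(\mathbb Z+\mathbb ZMz)$ [KLa]. Up to a root of unity and a power of $\mathsf q$, it equals
$$\prod_{n>0,\ n\equiv b\,(M)}(1-\xi^r\mathsf q^n)\prod_{n>0,\ n\equiv-b\,(M)}(1-\xi^{-r}\mathsf q^n).$$
In the tensor product of $\overline{\mathbb Q}$ with the group of modular units, put
$$u=-\tfrac12\sum_{r,b\bmod M}\hat\varphi(r)\varphi^{-1}(b)\otimes g_{r,b}.$$
Expanding logarithms gives $\log u=\mathcal G$ as formal series.

The group $\Gamma_0(M^2)$ acts on the indices by $(r,b)\mapsto(ra^{-1},ba)$, so it fixes $u$. The Galois action on $\mathsf q$-expansions multiplies $u$ by $\varphi$. Moreover $\sum_{j\bmod p}u(z+j/p)=0$, because $\sum_{j\bmod p}\hat\varphi(r+jM/p)=0$.

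Write $u=\sum_a\alpha_a\otimes u_a$, with the $\alpha_a$ linearly independent over $\mathbb Q$. The $\Gamma_0(M^2)$-invariance and the last relation then hold for each $u_a$, up to torsion. After taking powers, $u_a$ is a unit on $Y_0(M^2)$ with expansion in $1+\mathsf q\mathbb Z[\xi][[\mathsf q]]$, and $\prod_{\rho\in\mu_p}u_a(\rho\mathsf q)=1$.

Reducing modulo the prime above $p$ gives $u_a^p\equiv1$, hence $u_a\equiv1$. So $\log_pu_a$ is rigid analytic on $\mathfrak Y$, and $\mathcal G=\log_pu$ is a rigid function there. In particular,
$$\mathcal G(\psi)=\log_pu_\psi,\qquad u_\psi=\sum_g\psi(g)\,u(gx).\tag{5.1}$$

Values of Siegel functions at CM points are units outside $M$. Thus $u_\psi$ lies in the $\eta^{-1}$-eigenspace of $\overline{\mathbb Q}\otimes\mathcal O_{H,\Sigma}^\times$, where $H=K[c_i](\xi)$ and $\Sigma$ is the set of primes dividing $Mc_i$.

Since $\eta$ is non-trivial at each finite place of $\Sigma$, the unit theorem shows that this eigenspace is a line. The linear extension of the complex logarithm $\log|\cdot|^2$ is injective on it.

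Write $\varphi=\prod_{\ell\mid M}\varphi_\ell$. For $v\in S^+$ above $\ell$, define
$$Z_v=\begin{cases}\dfrac{\eta(v)-\ell^{-1}}{1-\eta(v)}&\text{if }\varphi_\ell=1,\\[2mm] \ell^{-a}\displaystyle\sum_{y\bmod\ell^a}\varphi_\ell(y)e^{-2\pi\sqrt{-1}y/\ell^a}&\text{if }\varphi_\ell\text{ has conductor }\ell^a>1.\end{cases}$$

**Lemma 5.3.** *Up to a root of unity, $\log|u_\psi|^2=L'_\Sigma(\eta,0)\prod_{v\in S^+}Z_v$.*

*Proof.* Kronecker's second limit formula says the following. The sum $\sum|w|^{-2s}$ over a non-trivial torsion coset of a lattice vanishes at $s=0$. Its derivative there is $-\log|\cdot|^2$ of the corresponding Siegel function. Therefore
$$\log|u(z)|^2=\frac12\frac{d}{ds}\Big|_{s=0}\sum_{r,b\in\mathbb Z}\hat\varphi(r)\varphi^{-1}(b)\,|r+bMz|^{-2s}.$$

Let $z$ represent $gx$, and put $\mathfrak a=\mathbb Z+\mathbb ZMz$. This is an invertible ideal of the order of conductor $c_i$, with
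$$\mathfrak M\mathfrak a=\mathbb ZM+\mathbb ZMz,\qquad\overline{\mathfrak M}\mathfrak a=\mathbb Z+\mathbb ZM^2z.$$
Put $\mathfrak b=(r+bMz)\mathfrak a^{-1}$. It is prime to $\overline{\mathfrak M}$ exactly when $(b,M)=1$.

Its norm is a quadratic form in $(r,b)$ whose outer coefficients are divisible by $M$. The middle coefficient $B$ satisfies $B\equiv-c_i\sqrt D\pmod{\mathfrak M}$. So $B$ is a unit modulo $M$, independent of $g$, and $N\mathfrak b\equiv Brb\pmod M$. It follows that
$$\hat\varphi(r)\varphi^{-1}(b)=\varphi(B)\hat\varphi(N\mathfrak b).$$

Also $\psi(g)=\psi(\mathfrak b\overline{\mathfrak M})$, and each $\mathfrak b$ occurs twice. Up to a root of unity, $\log|u_\psi|^2$ is thus the derivative at $0$ of
$$\sum_{(\mathfrak b,\overline{\mathfrak M})=1}\psi(\mathfrak b)\hat\varphi(N\mathfrak b)N\mathfrak b^{-s}.$$

The ideals not prime to $c_i$ contribute zero. Indeed, at $q\mid c_i$ the non-units of the order form $q\mathcal O_{K,q}$. This set is stable under $\mathcal O_{K,q}^\times$, on which $\psi$ is non-trivial.

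By the Chinese remainder theorem, the series is a root of unity times
$$L_\Sigma(\eta,s)\prod_{v\in S^+}\sum_{j\ge0}\hat\varphi_\ell(\ell^j)(X_v\ell^{-s})^j,\qquad X_v=\psi(v)\prod_{\ell'\ne\ell}\varphi_{\ell'}(\ell)^{-1}.$$

Let $\ell^m\parallel M$. If $\varphi_\ell=1$, then $X_v=\eta(v)$, and $\hat\varphi_\ell(\ell^j)$ equals $0$, $-1/\ell$ or $1-1/\ell$ according as $j<m-1$, $j=m-1$ or $j\ge m$. If $\varphi_\ell$ has conductor $\ell^a>1$, only $j=m-a$ contributes. In both cases the local factor at $s=0$ is a root of unity times $Z_v$. ∎

### 5.3 The class number formula

Let $X$ be a finitely generated $O_\zeta$-module of rank one, and let $x\in X\otimes\overline{\mathbb Q}_p$ be non-zero. Write $x=ax_0$, where $x_0$ generates $X$ modulo torsion, and put
$$[X:x]=\operatorname{val}(a)+|X_{\rm tors}|.$$

Let $\theta_\eta$ be the Stark element, that is, the element of the above eigenspace with $\log|\theta_\eta|^2=L'_\Sigma(\eta,0)$. Put $Y_\eta=O_\zeta(\eta)(1)$. Restriction to $H$ and Kummer theory place $\theta_\eta$ in $H^1(\mathcal O_{K,\Sigma},Y_\eta)\otimes\overline{\mathbb Q}_p$.

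**Theorem 5.4** (Bullach–Hofer). *For every prime $p$ split in $K$,*
$$[H^1(\mathcal O_{K,\Sigma},Y_\eta):\theta_\eta]=|H^2(\mathcal O_{K,\Sigma},Y_\eta)|.$$

Indeed, [BH, Theorem B] proves the $p$-part of the equivariant Tamagawa number conjecture at $s=0$ for every finite abelian extension $H/K$ when $p$ splits. It builds on work of Rubin, Bley and Johnson-Leung–Kings. The conjecture says that the leading terms of the $L$-functions give a basis of the determinant of $R\Gamma(\mathcal O_{H,\Sigma},\mathbb Z_p(1))$. The displayed formula is its specialization at $\eta$.

*Proof of Proposition 5.1.* Let $C_\eta$ be the actual Selmer complex of $Y_\eta$, defined as in §3. For most $i$ it agrees with $C(Y')\otimes O_\zeta$ modulo any fixed power of $p$. So it has the same finite cohomology. Its long exact sequence, (3.3) and Theorem 5.4 give
$$\deg C(Y')\operatorname{val}(\zeta-1)=[H^1_{\mathfrak p}:\theta_\eta]-|H^2_{\mathfrak p}|+\sum_{v\in S^+\setminus\{\mathfrak p\}}\big(|H^1_v|-|H^2_v|\big),\tag{5.2}$$
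with coefficients in $Y_\eta$.

*Places $v\mid\ell\ne p$.* If $\varphi_\ell=1$, then $|H^1_v|=\operatorname{val}(1-\ell\eta(v))$ and $|H^2_v|=\operatorname{val}(1-\eta(v))$. Otherwise inertia acts non-trivially on the residual character. Then both groups vanish, and $Z_v$ is a $p$-adic unit. In either case $v$ contributes $\operatorname{val}Z_v$.

*The place $\mathfrak p$.* Let $E/\mathbb Q_p$ be the tame extension cut out by $\eta$, with group $\Delta$ and maximal ideal $\mathfrak m$. Since $\eta|_\Delta\ne1$,
$$H^1_{\mathfrak p}=((1+\mathfrak m)\otimes O_\zeta(\eta))^\Delta.$$
The groups $1+\mathfrak m$ and $\mathfrak m$ have the same cohomologically trivial graded pieces. The logarithm identifies sufficiently small subgroups of them. So $[H^1_{\mathfrak p}:\theta_\eta]$ equals the index of $\log_p\theta_\eta$ in $(\mathfrak m\otimes O_\zeta(\eta))^\Delta$. There are two cases.

* If $\varphi_p=1$, a generator of this module has valuation $1$, and $|H^2_{\mathfrak p}|=\operatorname{val}(1-\eta(\mathfrak p))$.
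* Otherwise $\varphi_p=\omega^a$, where $\omega$ is the Teichmüller character and $1\le a\le p-2$. A generator has valuation $a/(p-1)$, and $H^2_{\mathfrak p}=0$. Stickelberger's theorem gives $\operatorname{val}Z_{\mathfrak p}=-a/(p-1)$.

In both cases $\mathfrak p$ contributes $\operatorname{val}\log_p\theta_\eta+\operatorname{val}Z_{\mathfrak p}$.

By Lemma 5.3, $u_\psi$ is a root of unity times $(\prod_v Z_v)\theta_\eta$. Thus (5.1) and (5.2) give
$$\operatorname{val}\mathcal G(\psi)=\deg C(Y')\operatorname{val}(\zeta-1).$$
The right side tends to zero as the order of $\zeta$ grows. Since $\mathcal F\equiv\mathcal G$ on $\mathfrak Y$, the same formula holds for $\mathcal F(\psi)$ when the order is large. Lemma 5.2 and Weierstrass preparation finish the proof. ∎

## 6. Kolyvagin's argument at a height-one prime

This section follows ideas of Kolyvagin [Ko] and Howard [Ho].

Fix a height-one prime $P\not\ni p$. Let $R=\Lambda_P$, with uniformizer $\varpi$ and residue field $B$. Put $\overline V=\mathbf T\otimes B$. Unless stated otherwise, cohomology has coefficients in $\mathbf T\otimes R$.

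As $\overline V$ is absolutely irreducible, $R\Gamma_n$ is represented by a free complex in degrees 1 and 2. Let $Z$ be the cokernel of the transposed differential. Then $\operatorname{Hom}(Z,R')=H^1_n(\mathbf T\otimes R')$ for every $R$-module $R'$. Poitou–Tate duality gives an exact sequence
$$H^1_n\to\bigoplus_vH^1_v\to Z\to H^2_n\to\bigoplus_vH^2_v\to0.\tag{6.1}$$

For local conditions $\mathscr F_v\subset H^1_v$, let $\mathrm{Sel}_{\mathscr F}$ be the Selmer module and put $X_{\mathscr F}=Z/\operatorname{im}\bigoplus_v\mathscr F_v$. For $\mathscr F\subset\mathscr F'$, the sequence (6.1) gives
$$0\to\mathrm{Sel}_{\mathscr F}\to\mathrm{Sel}_{\mathscr F'}\to\bigoplus_v\mathscr F'_v/\mathscr F_v\to X_{\mathscr F}\to X_{\mathscr F'}\to0.\tag{6.2}$$

For $n\supseteq c$, define $\mathscr F(n)$ by the following conditions:

* $H^f_v$ at $v\mid p$;
* $H_q^{\rm tr}$ at $q\in n\setminus c$;
* the whole group, which is torsion, at the other places of $S\cup c$.

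These conditions are saturated and are their own annihilators. Write $\mathrm{Sel}(n)$ and $X(n)$ for the resulting modules. Then $\kappa_n\in\mathrm{Sel}(n)=\operatorname{Hom}(X(n),R)$. Put
$$\delta(n)=\operatorname{length}X(n)_{\rm tors},\qquad\overline{\mathrm{Sel}}(n)=\operatorname{Hom}(X(n),B)\subset H^1_n(\overline V).$$

Call $n$ *good* if $\mathrm{Sel}(n)$ has rank one and $\kappa_n\ne0$. In that case write $\kappa_n=\varpi^{\iota(n)}s_n$, with $s_n$ a generator. By saturation, its reduction $\bar s_n$ is non-zero.

**Lemma 6.1.** *The set $c$ is good, and $2\operatorname{ord}_P\mathcal L-\operatorname{ord}_PC(T)\ge2\iota(c)-\delta(c)$.*

*Proof.* Let $t_v$ be the length of the torsion in $H^1_v$. It equals the length of $H^0_v(\mathbf T\otimes\operatorname{Frac}R/R)$ and, by duality, that of $H^2_{\bar v}$. For $q\in c$ this gives $t_q=2\operatorname{ord}_P(\chi(\sigma_q)-1)$.

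For $v\in S^+$ above $\ell\ne p$, it gives $t_v=\operatorname{ord}_P\mathcal E_v$. Indeed, $V^{I_\ell}$ is zero if $\ell^2\mid N$, and is otherwise a line with Frobenius eigenvalue $a_\ell\ell$.

Let $\mathscr G$ be the zero condition at $S^+$, with no condition elsewhere. By Corollary 3.2 and (6.1), $\mathrm{Sel}_{\mathscr G}=0$ and $C(T)_P$ has cohomology only in degree 2. The same sequence gives
$$\operatorname{ord}_PC(T)=\operatorname{length}X_{\mathscr G}+\sum_{v\in S^+}t_v+\sum_{q\in c}t_q.$$

Let $\mathscr H$ be $\mathscr F(c)$ with the condition at $\bar{\mathfrak p}$ removed. The sequence (6.2) for $\mathscr G\subset\mathscr H$ shows that $\mathrm{Sel}_{\mathscr H}$ has rank one. We have $\kappa_c\neq0$ by (4.3), (4.4) and Proposition 5.1. The quotient $\mathrm{Sel}_{\mathscr H}/\mathrm{Sel}(c)$ is torsion-free, so it vanishes. Hence $c$ is good.

Let $j$ be the exponent of $\varpi$ dividing $\operatorname{loc}_{\mathfrak p}s_c$ in $H^f_{\mathfrak p}$ modulo torsion. The same sequence gives
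$$\operatorname{length}X_{\mathscr G}=\operatorname{length}X_{\mathscr H}+j+\sum_{v\in S^+}t_v.$$

For $\mathscr F(c)\subset\mathscr H$, the sequence (6.2) becomes
$$0\to\operatorname{Hom}(H^f_{\mathfrak p},R)\to X(c)\to X_{\mathscr H}\to0.$$
The first term has colength $j$ in $X(c)/\text{torsion}=\operatorname{Hom}(\mathrm{Sel}(c),R)$. So $X_{\mathscr H}$ has length $\delta(c)+j$. Altogether,
$$\operatorname{ord}_PC(T)=\delta(c)+2j+2\sum_{v\in S^+}t_v+\sum_{q\in c}t_q.$$

By Lemma 4.2(2), the exponent of $\varpi$ dividing $\mathbf u$ in $H^f_{\mathfrak p}$ modulo torsion is at most $\operatorname{ord}_P\mathcal E_{\mathfrak p}-t_{\mathfrak p}$. Then (4.3) and (4.4) give
$$\operatorname{ord}_P\mathcal L\ge\iota(c)+j+\sum_{v\in S^+}t_v+\tfrac12\sum_{q\in c}t_q.$$
Comparing the last two displays proves the lemma. ∎

**Lemma 6.2.** *Suppose $n$ is good, $q\notin n$ and $\bar s_n(\mathrm{Fr}_q)\ne0$. Then $nq$ is good, and for some $a\ge0$,*
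$$\iota(nq)=\iota(n)-a,\qquad\delta(nq)=\delta(n)-2a.$$
*If evaluation at $\mathrm{Fr}_q$ maps $\overline{\mathrm{Sel}}(n)$ onto $\overline V$, then $a>0$.*

*Proof.* Extend $f_1=\operatorname{loc}_qs_n$ to a basis $f_1,f_2$ of $H^{\rm ur}_q$. Let $h_1,h_2$ be the dual basis of $H_q^{\rm tr}$. Let $\mathrm{Sel}^q$ and $X^q$ be the modules with no condition at $q$. Then
$$0\to\mathrm{Sel}(n)\to\mathrm{Sel}^q\to H^{\rm tr}_q\to X(n)\to X^q\to0.$$

The image of $h_1$ generates $X(n)$ modulo torsion. The image of $h_2$ is torsion, and generates a submodule of some length $a$. Under the surjectivity hypothesis, $h_2$ pairs non-trivially with $\overline{\mathrm{Sel}}(n)$, so $a>0$. In all cases $X^q$ has length $\delta(n)-a$.

It follows that $\mathrm{Sel}^q=Rs_n\oplus Rs'$, where we may arrange $\operatorname{loc}_qs'=bf_2+\varpi^ah_2$. Global reciprocity and symmetry give $0=\langle s',s'\rangle_q=2b\varpi^a$. So $b=0$ and $\mathrm{Sel}(nq)=Rs'$.

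The sequence (6.2) for the transverse condition now gives
$$0\to Rf_2\to X(nq)\to X^q\to0.$$
Since $\langle f_2,s'\rangle_q=\varpi^a$, the module $X^q$ has length $\delta(nq)+a$. Hence $\delta(nq)=\delta(n)-2a$.

Finally, Lemma 4.1 shows that $\kappa_{nq}(\sigma_q)$ is divisible by exactly $\varpi^{\iota(n)}$. So $\iota(nq)+a=\iota(n)$. ∎

**Lemma 6.3.** *There is a good $n$ with $2\iota(n)=2\iota(c)-\delta(c)$.*

*Proof.* Lemma 6.2 preserves $2\iota-\delta$. It therefore suffices to lower $\delta(n)$ whenever it is positive. In that situation $\dim\overline{\mathrm{Sel}}(n)\ge2$. Let $\chi_P$ be the reduction of $\chi$ modulo $P$.

**Case 1: $\chi_P^2\ne1$.** We claim that $\overline V$ is not isomorphic to its conjugate $\overline V^\tau=V\otimes\chi_P^{-1}$. Otherwise $\chi_P^2$ is a quadratic self-twist of $V$. It factors through the action on $V$, so it comes from a character of $G_K$. That character is unramified everywhere, since a fixed prime does not divide $c_i$ for most $i$. By (I1), $f$ has CM by a field $K_0$ and the character cuts out $KK_0/K$. But this extension is ramified, because the primes ramified in $K_0$ divide $N$ and so split in $K$. This proves the claim.

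Choose $x\in\overline{\mathrm{Sel}}(n)$ independent of $\bar s_n$. By Lemma 2.1(1) and Schur's lemma, the image of
$$\mathcal N\to\overline V^{\oplus2}\oplus(\overline V^\tau)^{\oplus2},\qquad g\mapsto\big(\bar s_n(g),x(g),\bar s_n(\tau g\tau),x(\tau g\tau)\big)$$
spans the target. It is an additive subgroup in characteristic zero, so it is Zariski dense. Thus $\Phi_{\bar s_n}(g)$ and $\Phi_x(g)$ are independent for some $g$. Lemmas 2.1 and 6.2 then lower $\delta$.

**Case 2: $\chi_P^2=1$.** Since $\nu$ is surjective, $P$ is $(t)$, or possibly $(t+2)$ when $p=2$. So $P$ is stable under $1+t\mapsto(1+t)^{-1}$. Complex conjugation then acts semilinearly on $\mathrm{Sel}(n)$ and linearly on $\overline{\mathrm{Sel}}(n)$. The class $\bar s_n$ is an eigenvector, say of sign $\varepsilon$.

Let $V^\pm$ be the two eigenlines of $\tau$ on $V$. For a class $x$ of sign $\pm$, we have $\Phi_x(g)=(1\pm\tau)x(g)$. If $x\ne0$, this is not identically zero, by irreducibility. When $F_q\in\tau\mathcal N$, the element $F_q$ inverts tame inertia in the limit, and so
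$$x(\mathrm{Fr}_q)\in V^\pm,\qquad x(\sigma_q)\in V^\mp.\tag{6.3}$$

If $\overline{\mathrm{Sel}}(n)$ contains $x\neq0$ of sign $-\varepsilon$, choose $q$ at which both $x$ and $\bar s_n$ are non-zero. Then $a>0$ in Lemma 6.2.

Otherwise choose any $q$ as in Lemma 2.1 with $\bar s_n(\mathrm{Fr}_q)\neq0$. If $a>0$ we are done, so suppose $a=0$. By Lemma 4.1, $\bar s_{nq}(\sigma_q)$ is a non-zero element of $V^\varepsilon$. So $\bar s_{nq}$ has sign $-\varepsilon$.

By (6.3) and the dimension bound, some non-zero class in $\overline{\mathrm{Sel}}(n)$ vanishes at $q$. It lies in $\overline{\mathrm{Sel}}(nq)$ and has sign $\varepsilon$. Both signs now occur, so the next step lowers $\delta$. ∎

**Proposition 6.4.** *Some class $\kappa_n^0\in H^1_n(V)$ is non-zero.*

*Proof.* By Lemmas 6.1 and 6.3, for each $P\not\ni p$ there is a good set $n_P$ with
$$2\operatorname{ord}_P\mathcal L-\operatorname{ord}_PC(T)\ge2\iota(n_P)\ge0.$$
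Multiply by $\deg P$ and sum over $P$. The left side sums to $2\deg\mathcal L-\deg C(T)$. This is zero by Corollary 3.2 and Proposition 5.1. Hence every $\iota(n_P)$ is zero. For $P=(t)$, this says that $\kappa_{n_P}$ has non-zero specialization at $t=0$. ∎

## 7. Proofs of the theorems

We now use the trivial tame character and coefficients in $V$. The group $H^1_v(V)$ vanishes for $v\in S$ prime to $p$. The Selmer group $H^1_f(K,V)$ has $\tau$-eigenspaces of dimensions $r^\pm$.

### Proof of Theorem A

First, non-vanishing in depth $m$ is equivalent to having $\kappa^0_n\ne0$ for some set $n$ of $m$ ultraprimes. In one direction, a non-torsion element of $H^1_n(T)$ has order at least $p^{j-b}$ in $H^1_n(T/p^j)$, for a fixed $b$. Conversely, suppose $c_i(n_i)$ has order at least $p^{i-b}$ for all $i$. Its reduction modulo $p^j$ then has order at least $p^{j-b}$, so the limit class is non-torsion.

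Proposition 6.4 therefore proves the first assertion. Let $m$ be the least depth. We compute it by Kolyvagin's argument [Ko].

The class $\kappa^0_n$ has sign $\varepsilon_0(-1)^{|n|}$ for a fixed $\varepsilon_0$. This is the calculation of [Gr, Props. 5.3–5.4]; the cuspidal torsion point occurring there disappears on inverting $p$. By (6.3), the eigenspaces of $H_q^{\rm ur}$ and $H_q^{\rm tr}$ are lines. An unramified line and a transverse line of the same sign pair perfectly. Lemmas 2.1 and 4.1 thus give:

$(*)$ *If $\kappa^0_n\neq0$, and $x\neq0$ is a class of the opposite sign, there is a new $q'$ with $\operatorname{loc}_{q'}\kappa^0_n\ne0$ and $\langle\kappa^0_{nq'},x\rangle_{q'}\ne0$.*

**Upper bound.** Suppose $\kappa_n^0\ne0$ has sign $\varepsilon$. By $(*)$ and reciprocity, a class in $H^1_f(K,V)^{-\varepsilon}$ that vanishes at every $q\in n$ is zero. Hence $r^{-\varepsilon}\le|n|$.

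Apply this with $|n|=m$, and then to $nq'$, where $\operatorname{loc}_{q'}\kappa^0_n\ne0$. We obtain
$$r^{-\varepsilon}\le m,\qquad r^\varepsilon\le m+1.$$

**Lower bound.** Let $|n|=m$ and $\kappa_n^0\neq0$. By minimality and Lemma 4.1, $\kappa_n^0$ vanishes locally at every $q\in n$. So it lies in $H^1_f(K,V)^\varepsilon$. This settles the case $m=0$.

If $m>0$, take $q\in n$. Consider the classes of sign $-\varepsilon$ that are finite at $p$, transverse at $n\setminus\{q\}$ and unrestricted at $q$. By Poitou–Tate duality, their image in the plane $H_q^1(V)^{-\varepsilon}$ is a line. So there is a non-zero such class $x$.

Choose $q'$ by $(*)$. Reciprocity forces $\operatorname{loc}_q\kappa^0_{nq'}\ne0$. By Lemma 4.1, the class for $(n\setminus\{q\})\cup\{q'\}$ is non-zero.

Repeat this replacement. We obtain sets $n^{(a)}=\{q_{a+1},\dots,q_{a+m}\}$ for $0\le a\le m$, with $\operatorname{loc}_{q_{a+m+1}}\kappa^0_{n^{(a)}}\ne0$. The class $\kappa^0_{n^{(a)}}$ vanishes at $q_{m+1},\dots,q_{m+a}$. The localizations at $q_{m+1},\dots,q_{2m+1}$ therefore form an invertible triangular matrix. Hence $r^\varepsilon\ge m+1$.

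The two bounds give $\max(r^+,r^-)=m+1$. ∎

### Proof of Theorem B

By (I3), choose $K$ split at all primes dividing $6Np$, with $\operatorname{ord}_{s=1}L(f\otimes\chi_K,s)\le1$. Then $r^-\le1$ by (I2), and $r^+\le1$ by hypothesis.

By Theorem A the least depth is zero. This means that $y_K$ is non-torsion. By (I2), each product $L(f^\sigma,s)L(f^\sigma\otimes\chi_K,s)$ has a simple zero at $1$.

Thus $L(f^\sigma,s)$ vanishes to some order $r'\le1$. By (I2) again, $A(\mathbb Q)$ has rank $r'\dim A$ and the Tate–Shafarevich group is finite. Hence $r'=r(A)=r$. ∎

## References

* [BCGS] A. Burungale, F. Castella, G. Grossi, C. Skinner, *Non-vanishing of Kolyvagin systems and Iwasawa theory*, arXiv:2312.09301.
* [BDP] M. Bertolini, H. Darmon, K. Prasanna, *Generalized Heegner cycles and p-adic Rankin L-series*, Duke Math. J. 162 (2013).
* [BFH] D. Bump, S. Friedberg, J. Hoffstein, *Nonvanishing theorems for L-functions of modular forms and their derivatives*, Invent. Math. 102 (1990).
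* [BH] D. Bullach, M. Hofer, *The equivariant Tamagawa number conjecture for abelian extensions of imaginary quadratic fields*, Doc. Math. 28 (2023); arXiv:2102.01545.
* [Bo] F. Bogomolov, *Sur l'algébricité des représentations l-adiques*, C. R. Acad. Sci. Paris 290 (1980).
* [BT1] A. Burungale, Y. Tian, *A rank zero p-converse to a theorem of Gross–Zagier, Kolyvagin and Rubin*, Ann. of Math. (2026).
* [BT2] A. Burungale, Y. Tian, *A rank-zero 2-converse to the Gross–Zagier and Kolyvagin theorem for elliptic curves with abelian two-division field*, arXiv:2611.11566.
* [BT3] A. Burungale, Y. Tian, *Notes on the p-converse to the Gross–Zagier and Kolyvagin theorem for odd p, as announced by OpenAI*, arXiv:2612.09147.
* [CGLS] F. Castella, G. Grossi, J. Lee, C. Skinner, *On the anticyclotomic Iwasawa theory of rational elliptic curves at Eisenstein primes*, Invent. Math. 227 (2022).
* [FW] Y. Fan, X. Wan, *p-adic Waldspurger formula for non-split primes and converse of Gross–Zagier and Kolyvagin theorem*, arXiv:2304.09806.
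* [Gr] B. Gross, *Kolyvagin's work on modular elliptic curves*, in *L-functions and Arithmetic*, LMS Lecture Notes 153 (1991).
* [GV] R. Greenberg, V. Vatsal, *On the Iwasawa invariants of elliptic curves*, Invent. Math. 142 (2000).
* [GZ] B. Gross, D. Zagier, *Heegner points and derivatives of L-series*, Invent. Math. 84 (1986).
* [Ho] B. Howard, *The Heegner point Kolyvagin system*, Compos. Math. 140 (2004).
* [Ki] C.-H. Kim, *On the arithmetic of Tate–Shafarevich groups via Kolyvagin's conjecture*, arXiv:2609.15328.
* [KLa] D. Kubert, S. Lang, *Modular Units*, Springer, 1981.
* [KLi] D. Kriz, C. Li, *Goldfeld's conjecture and congruences between Heegner points*, Forum Math. Sigma 7 (2019).
* [KLo] V. Kolyvagin, D. Logachev, *Finiteness of the Shafarevich–Tate group and the group of rational points for some modular abelian varieties*, Leningrad Math. J. 1 (1990).
* [KM] N. Katz, B. Mazur, *Arithmetic Moduli of Elliptic Curves*, Princeton, 1985.
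* [Ko] V. Kolyvagin, *On the structure of Selmer groups*, Math. Ann. 291 (1991).
* [Kr] D. Kriz, *Supersingular main conjectures, Sylvester's conjecture and Goldfeld's conjecture*, arXiv:2002.04767.
* [KY] T. Keller, M. Yin, arXiv:2402.12781 and arXiv:2410.23241.
* [LZ] A. Lei, L. Zhao, *Kolyvagin's conjecture at non-ordinary primes*, arXiv:2609.13088.
* [Mc] W. McCallum, *Kolyvagin's work on Shafarevich–Tate groups*, in *L-functions and Arithmetic*, LMS Lecture Notes 153 (1991).
* [OA] OpenAI, *The Selmer converse for elliptic curves at every prime*; *Goldfeld's analytic density conjecture and the 2-converse for elliptic curves*; *Exact Birch–Swinnerton-Dyer formula from low Selmer corank*. Preprints, github.com/openai/math, 2026.
* [Ri] K. Ribet, *Galois representations attached to eigenforms with Nebentypus*, Lecture Notes in Math. 601 (1977).
* [Su] Z. Sun, *Nonvanishing of 2-primary Kolyvagin classes via simultaneous quadratic twists*, arXiv:2610.31631.
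* [Sw] N. Sweeting, *Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory*, arXiv:2012.11771.
* [Zh] W. Zhang, *Selmer groups and the indivisibility of Heegner points*, Camb. J. Math. 2 (2014).
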